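# The sharp central limit theorem for high-dimensional maxima

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a sum of independent centered vectors in $\mathbb R^p$ with entries bounded by $\delta$, and let $Z$ be Gaussian with the same covariance, which may be singular. For unit coordinate variances, we prove that the laws of $S$ and $Z$ differ on rectangles by at most $C\delta\log(ep)\,\mathbb E\|Z\|_\infty$. This matches known lower bounds and proves a conjecture of Chernozhukov, Chetverikov, Kato and Koike. With no assumption on the variances, we prove that $\max_jS_j$ and $\max_jZ_j$ can be coupled with mean error at most $C\delta\log(ep)$, which is also optimal. Consequently, the supremum of an empirical process over any bounded VC-type class has a Gaussian coupling at the rate $n^{-1/2}\log n$. We apply the results to spectral regression with arbitrary design and data-driven tuning.

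## 1. Introduction

Simultaneous inference in high-dimensional regression rests on Gaussian approximation of a maximum. Wang, Zhang and Zhang [WZZ] prove such approximations, without rates, for spectral estimators with ill-conditioned designs. Their bootstrap theorem requires full column rank and deterministic tuning, and they leave both restrictions as open directions.

A rank-deficient design gives a singular covariance matrix, and so does treating a long tuning path at once. Ill-conditioning can also make the coordinate variances very unequal. The underlying question is how accurate Gaussian approximation is when nothing is assumed about the covariance. We determine the optimal order.

Throughout, $\xi_1,\dots,\xi_n$ are independent, centered, square-integrable vectors in $\mathbb R^p$, not necessarily identically distributed. Put
$$S=\sum_i\xi_i,\qquad \Sigma=\operatorname{Cov}S,\qquad \sigma_j^2=\Sigma_{jj},\qquad Z\sim N(0,\Sigma),$$
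$$L=2+\log p,\qquad g=\mathbb E\|Z\|_\infty,\qquad M(x)=\max_jx_j .$$
The letters $C,c$ denote positive absolute constants.

### Previous results

Suppose $\|\xi_i\|_\infty\le\delta$ and all $\sigma_j=1$; typically $\delta=B/\sqrt n$. The following bounds on the error over rectangles are known.

- For unrestricted $\Sigma$, the rates $n^{-1/8}$, $n^{-1/6}$, $n^{-1/4}$ and $n^{-1/3}$, up to logarithms, were proved in [CCK13], [CCK17], [CCKK22] and [GZ], respectively.
- If the smallest eigenvalue of $\Sigma$ is bounded below, [CCK23] gives $\delta L^{3/2}\log n$. Aronow and Lopatto [AL] removed the factor $\log n$.
- For unrestricted $\Sigma$ and i.i.d. summands, Lopes and Masini [LM] obtained $\delta\log^{5/2}(pn)\log n$.
- The best general bound is due to Chernozhukov, Chetverikov, Kato and Koike [CCKK26]:
$$C\,\delta gL\,\sqrt{\min\{L,\ 1+\log_+(1/(\delta\sqrt L))\}} .$$
They remove the square root when all pairwise correlations are bounded away from $\pm1$. They prove lower bounds of order $\delta gL$, for $g$ ranging from a constant to order $\sqrt L$. They pose the removal of the square root in general as a conjecture.

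These bounds deteriorate when some $\sigma_j$ is small, because $\delta$ must be measured after standardizing the coordinates. The couplings I know of that allow arbitrary variances and very large $p$ have polynomially slower rates. For example, the coupling of suprema of empirical processes in [CCK14] has rate $n^{-1/6}$, up to logarithms.

### New results

**Theorem 1.** If $\|\xi_i\|_\infty\le\delta$ almost surely and all $\sigma_j=1$, then
$$\sup_{A\text{ rectangle}}|\mathbb P(S\in A)-\mathbb P(Z\in A)|\le C\,\delta gL .$$

This is the conjecture of [CCKK26]. Since $g\le C\sqrt L$, it gives the bound $CB\,(L^3/n)^{1/2}$ for every correlation matrix.

The second theorem needs no assumption beyond the standing ones. Let $W_1$ denote the Wasserstein distance, the smallest mean absolute difference over all couplings.

**Theorem 2.** For every $y\in\mathbb R^p$,
$$W_1\big(M(S+y),\,M(Z+y)\big)\le C\,L\,\Big(\mathbb E\max_i\|\xi_i\|_\infty^2\Big)^{1/2}.$$

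For bounded summands the bound is $C\delta L$, whatever $n$ and $\Sigma$ are. This is the size of the non-Gaussian term in Bernstein's inequality.

The order is optimal. Take $p=2^n$, index the coordinates by $s\in\{\pm1\}^n$, and let $S_s=\delta\sum_is_i\epsilon_i$ with independent signs $\epsilon_i$. Then $M(S)=\delta n$, while $\mathbb EM(Z)=\delta n\sqrt{2/\pi}$. Adding further summands that are common to all coordinates preserves the gap between the means.

**Corollary 3 (empirical processes).** Let $\mathcal F$ be a countable class with envelope $\mathsf F\in L^2(P)$. Suppose that, for some $A\ge e$ and $v\ge1$, its covering numbers satisfy $\mathcal N(\mathcal F,L^2(Q),s\|\mathsf F\|_{Q,2})\le(A/s)^v$ for all probability measures $Q$ and $0<s\le1$. Let $\mathbb G_n$ be the empirical process of an i.i.d. sample $(\mathsf x_i)$ from $P$, and let $\mathbb G_P$ be the $P$-Brownian bridge. With $m_n^2=\mathbb E\max_{i\le n}\mathsf F(\mathsf x_i)^2$,
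$$W_1\Big(\sup_{\mathcal F}\mathbb G_n,\ \sup_{\mathcal F}\mathbb G_P\Big)\le C\,\frac{m_n\,v\log(An)}{\sqrt n}.$$

For bounded classes this is the rate that [KMT] gives for intervals on the line. A coupling of the whole process at this rate is impossible in general [Be].

Next consider the model $\mathbf Y=\mathbf X\boldsymbol\beta+\mathbf e$ of [WZZ]. The fixed design may have any rank, and the errors $\mathbf e_i$ are independent and centered with variance $\sigma^2$. Take any finite family of linear estimators $\hat{\boldsymbol\beta}_\alpha=\mathbf A_\alpha\mathbf Y$ with deterministic matrices $\mathbf A_\alpha$. Examples are ordinary or debiased spectral estimators on a grid, or the iterates of an iterative method.

Let $\boldsymbol\beta_\alpha=\mathbf A_\alpha\mathbf X\boldsymbol\beta$. Let $\mathbf a_{\alpha j}$ be the nonzero rows of the matrices $\mathbf A_\alpha$, and let $p$ be their total number. For $\mathbf z\sim N(0,I_n)$, set
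$$T=\max_{\alpha,j}\frac{|\hat\beta_{\alpha j}-\beta_{\alpha j}|}{\|\mathbf a_{\alpha j}\|_2},\qquad T^*=\max_{\alpha,j}\frac{|\mathbf a_{\alpha j}\cdot\mathbf z|}{\|\mathbf a_{\alpha j}\|_2},\qquad \mu=\max_{\alpha,j}\frac{\|\mathbf a_{\alpha j}\|_\infty}{\|\mathbf a_{\alpha j}\|_2}.$$

**Corollary 4 (spectral regression).** Let $q$ be the $(1-\alpha^*)$-quantile of $T^*$, and let $g=\mathbb ET^*$. If $\mathbb P(|\hat\sigma/\sigma-1|>\zeta)\le\zeta'$, then
$$|\mathbb P(T\le\hat\sigma q)-(1-\alpha^*)|\le\Delta+gq\zeta+\zeta'.$$
Here $\Delta=CB\mu gL$ if $|\mathbf e_i|\le B\sigma$, and $\Delta=C(B\mu gL)^{1/2}$ if only $\mathbb E\max_i\mathbf e_i^2\le B^2\sigma^2$.

As in [BBBZZ], the event $T\le\hat\sigma q$ gives coverage for every data-driven choice of method, stopping time and retained coordinates. The target is the filtered parameter $\boldsymbol\beta_\alpha$. Covering $\boldsymbol\beta$ itself still requires bias and identifiability conditions such as those in [WZZ].

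### Method

We interpolate between $S$ and $Z$. The first partial derivatives of a smoothed orthant indicator are, up to sign, log-concave. This bounds the interpolation error by their Fisher information plus a total derivative. Estimating that information separately at each time scale loses a logarithm.

The new step is to shift each coordinate by a small multiple of the logarithm of the corresponding partial derivative. The shift has size $O(\delta L)$ and is paid for only at the endpoints. Along the interpolation it produces a term of the correct sign, which absorbs the Fisher information at all scales at once.

The other ingredients have precedents. Soft-max and logistic smoothing appear in [CCK13, CCKK26]. Log-concavity of facet measures and a variational formula for their curvature are used in [LM]; the formula is of the type found in [BBN]. The normal-cone argument comes from [Na, FKLZ]. The symmetric expansion in Section 5 follows [FK, CCKK26].

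## 2. Setup

### Reductions

*Bounded summands suffice in Theorem 2.* Let $m^2=\mathbb E\max_i\|\xi_i\|_\infty^2$ and $E_i=\{\|\xi_i\|_\infty>2m\}$, so that $\mathbb P(\bigcup E_i)\le1/4$. The events "only $E_i$ occurs" are disjoint, so independence gives $\sum_i\mathbb E\|\xi_i\|_\infty^21_{E_i}\le4m^2/3$.

Let $S''$ be the centered version of $\sum_i\xi_i1_{E_i}$. Then $\mathbb E\|S''\|_\infty\le4m/3$ and $\operatorname{Var}S_j''\le4m^2/3$. A Gaussian pair $(Z',Z'')$ with the covariance of $(S-S'',S'')$ therefore satisfies $\mathbb E\|Z''\|_\infty\le Cm\sqrt L$. The summands of $S-S''$ are bounded by $4m$. So we may assume $\|\xi_i\|_\infty\le\delta$ and prove the bound $C\delta L$.

*Orthants suffice in Theorem 1.* Replacing $S$ by $(S,-S)$ leaves $g$ unchanged, so it suffices to bound
$$\rho=\sup_y|\mathbb P(S\le y)-\mathbb P(Z\le y)|.$$
Since $g\ge\sqrt{2/\pi}$, we may also assume $\delta L\le1$.

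*We may assume $\Sigma$ is invertible.* Add one more summand, a small multiple of a vector of independent signs. In Theorem 1, restandardize. Then let the multiple tend to zero, using in Theorem 1 that the distribution function of $Z$ is continuous.

Write $|v|_*=\|\Sigma^{-1/2}v\|_2$. Then $\sum_i\mathbb E|\xi_i|_*^2=\mathbb E|Z|_*^2=p$.

### Smoothing

Let $\nu>0$ be a sufficiently small absolute constant. **Until $\nu$ is fixed in Section 6, the constants $C$ do not depend on $\nu$.** Set
$$\lambda=\nu/\delta,\qquad \beta=\nu^2/\delta,\qquad \kappa=\beta/L,\qquad \tau=\tfrac12p^{-12},$$
$$F(x)=\beta^{-1}\log\sum_je^{\beta x_j},\qquad \pi=\nabla F,\qquad h=\frac1{1+e^{\kappa F}},\qquad b(s)=\frac{\kappa e^{\kappa s}}{(1+e^{\kappa s})^2}.$$
The vector $\pi$ is a probability vector, and $M\le F\le M+1/\kappa$. Also $|b'|\le\kappa b$ and $(\log b)''=-2\kappa b$. Define
$$\psi_j=-\partial_jh=b(F)\pi_j=e^{\beta x_j-\Phi},\qquad \Phi=\beta F-\log b(F).$$
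Then $\nabla\Phi=\gamma\pi$, where $\gamma=\beta+\kappa\tanh(\kappa F/2)\in[\beta/2,3\beta/2]$.

For $t\in[0,1]$, usually suppressed in the notation, put
$$U(x)=\mathbb Eh(x+\sqrt tZ),\qquad u_j=-\partial_jU=\mathbb E\psi_j(x+\sqrt tZ),\qquad f=\sum_ju_j .$$
We write $\partial_v$ for the derivative in direction $v$, and $\mathbf 1$ for the all-ones vector.

From $\partial_v\log\psi_j=\beta v_j-\gamma\,\pi\cdot v$ and $\sum_j\psi_j\pi_k=\psi_k$ we get
$$|\partial_v\log\psi_j|,\ |\partial_v\log u_j|\le3\beta\|v\|_\infty,\qquad \sum_j|\partial_vu_j|\le3\beta\sum_ju_j|v_j|. \tag{1}$$
Since $f(x)=\mathbb Eb(F(x+\sqrt tZ))$,
$$|\partial_jf|\le\kappa u_j,\qquad f(x')\le ef(x)\ \text{ if }\|x'-x\|_\infty\le1/\kappa,\qquad \int f(x-r\mathbf 1)\,dr=1. \tag{2}$$

Let $\chi(s)=\kappa e^{-\kappa|s|}$ and $\tilde\chi(s)=\beta e^{-\beta|s|/2}$. Because $\kappa\le\beta/2$, we have $b(F)\pi_j^{1/2}\le\chi(x_j)$. Also $\beta(\pi_j\pi_k)^{1/2}\le\tilde\chi(x_j-x_k)$, and $\partial_k\psi_j=-\gamma\pi_k\psi_j$ for $k\ne j$. Hence, for $k\ne j$ and $\|v\|_\infty\le2\delta$,
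$$\psi_j\le\chi(x_j),\qquad |\partial_k\psi_j|+|\partial_v\partial_k\psi_j|\le C\chi(x_j)\tilde\chi(x_j-x_k). \tag{3}$$

Gaussian integration by parts gives, with Hermite polynomials $\mathrm{He}_m$,
$$\partial_v^m\,\mathbb E\varphi(x+\sqrt tZ)=\Big(\frac{|v|_*}{\sqrt t}\Big)^m\mathbb E\Big[\mathrm{He}_m\Big(\frac{v^\top\Sigma^{-1}Z}{|v|_*}\Big)\varphi(x+\sqrt tZ)\Big]. \tag{4}$$
The argument of $\mathrm{He}_m$ is standard normal and is at most $|Z|_*$ in absolute value. For $v=\Sigma e_j$ we have $|v|_*=\sigma_j$, and the argument is $z_j:=Z_j/\sigma_j$.

### Interpolation

Fix $y$ and take $Z$ independent of the summands. For $r\in\mathbb R$, put
$$a=\sqrt{1-t},\qquad X=aS+y-r\mathbf 1,\qquad \tilde X=X+\sqrt tZ,\qquad D(t)=\mathbb EU(X)=\mathbb Eh(\tilde X).$$
All expectations involving $X$ are functions of $r$. We treat two cases together.

- **Case K (Theorem 1).** The norm $\|\cdot\|$ is the supremum over $r$, and $\Lambda=g+\kappa\rho$.
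- **Case W (Theorem 2).** The norm $\|\cdot\|$ is that of $L^1(dr)$, and $\Lambda=1$.

Sections 4 and 5 prove the following estimates in both cases.

**Proposition A.** $\|D(\tau)-D(1)\|\le C\delta L\Lambda/\nu$.

**Proposition B.** $\|D(0)-D(\tau)\|\le C\delta L\Lambda$.

## 3. Two lemmas

At each point $x$, define quadratic forms in $v$ by
$$H_j(v)=-\partial_v^2\log u_j,\qquad I(v)=\sum_j\frac{(\partial_vu_j)^2}{u_j},\qquad N(v)=I(v)+\sum_ju_jH_j(v).$$
Summing $\partial_v^2u_j=(\partial_vu_j)^2/u_j-u_jH_j(v)$ over $j$ gives
$$N(v)=2I(v)-\partial_v^2f. \tag{5}$$

**Lemma 5.** Each $H_j$ is nonnegative. Moreover:

(a) $\sum_j|\partial_v\partial_{v'}u_j|\le\sqrt{N(v)N(v')}$.

(b) $N(v)\le C\beta^2\sum_ju_jv_j^2$.

(c) If $\|x'-x\|_\infty\le1/\beta$, then $N(v)$ at $x'$ is at most $C$ times $N(v)$ at $x$.

*Proof.* We have
$$\partial_v^2\Phi=\gamma\beta\operatorname{Var}_\pi(v)+2\kappa b(F)(\pi\cdot v)^2\le2\beta^2\sum_k\pi_kv_k^2. \tag{6}$$
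Since $\kappa b\le\beta^2$, the form $\partial_v^2\Phi$ is within absolute factors of
$$\beta^2\sum_{j,k}\pi_j\pi_k(v_j-v_k)^2+\kappa b(F)\sum_k\pi_kv_k^2 .$$
So it changes by at most a factor $C$ under a shift of sup norm at most $1/\beta$.

Let $A=(t\Sigma)^{1/2}$. Let $\mu$ be the probability measure with density proportional to $e^{-Q(z)}=\psi_j(x+Az)e^{-|z|^2/2}$. With $\Phi$ evaluated at $x+Az$, differentiation gives
$$H_j(v)=\mathbb E_\mu\partial_v^2\Phi-\operatorname{Var}_\mu(\partial_v\Phi). \tag{7}$$

Put $\mathcal L=\Delta-\nabla Q\cdot\nabla$. The functions $\mathcal L\varphi$, $\varphi\in C_c^\infty$, are dense among the mean-zero functions in $L^2(\mu)$. Indeed, a function $q$ orthogonal to all of them is smooth and satisfies $\mathcal Lq=0$. Then $\int|\nabla(\varphi q)|^2d\mu=\int q^2|\nabla\varphi|^2d\mu$, and taking cutoffs $\varphi\uparrow1$ shows that $q$ is constant.

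Therefore $\operatorname{Var}_\mu(q)=\sup_\varphi\mathbb E_\mu[2\nabla q\cdot\nabla\varphi-(\mathcal L\varphi)^2]$ for $q=\partial_v\Phi$. Bochner's identity states that $\mathbb E_\mu(\mathcal L\varphi)^2=\mathbb E_\mu[\nabla\varphi^\top\nabla^2Q\,\nabla\varphi+\|\nabla^2\varphi\|_{HS}^2]$. Inserting these into (7) and completing the square,
$$H_j(v)=\inf_\varphi\mathbb E_\mu\Big[(v-A\nabla\varphi)^\top\nabla^2\Phi\,(v-A\nabla\varphi)+|\nabla\varphi|^2+\|\nabla^2\varphi\|_{HS}^2\Big]. \tag{8}$$
Thus $H_j\ge0$, and (a) follows from Cauchy–Schwarz.

For (b), use $(\partial_vu_j)^2/u_j\le\mathbb E[\psi_j(\partial_v\log\psi_j)^2]$ and $u_jH_j(v)\le\mathbb E[\psi_j\partial_v^2\Phi]$. Sum over $j$, using (6) and $\sum_j\psi_j\pi_k=\psi_k$.

For (c), note that $u_j$, the density of $\mu$ and the form $\nabla^2\Phi$ all change by bounded factors on the segment from $x$ to $x'$. By (8), so does $H_j$. By (6) and (7), $H_j(x'-x)\le2$ everywhere. Cauchy–Schwarz along the segment then gives
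$$|\partial_v\log u_j(x')-\partial_v\log u_j(x)|\le C\sqrt{H_j(v)},$$
with the right side evaluated at $x$. This proves (c). ∎

**Lemma 6.** In Case K, $M(Z+y)$ has density at most $g$. Moreover $f\le g/\sqrt t$, and for $R\ge1$,
$$\sum_{j<k}(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}\;\partial_j\partial_kU\le\frac{CR}{\sqrt t}\,\bar f+\frac{p^2e^{-R^2/2}}t, \tag{9}$$
where $\bar f(x)$ is the average of $f(x-s\mathbf 1)$ over $0\le s\le\sqrt t/R$. Each term on the left is nonnegative.

*Proof.* Write $Z_j=\mathsf n_j\cdot z$, with $z$ standard Gaussian and $\mathsf n_j$ linearly independent unit vectors. Let $K=\{z:Z\le y\}$ and $\mathcal P(y)=\mathbb P(z\in K)$.

For $J=\{j\}$ or $\{j,k\}$, let $K_J$ be the face of $K$ where exactly the constraints in $J$ are tight. Let $\mathcal C_J$ be the relatively open cone generated by $(\mathsf n_j)_{j\in J}$. The point of $K$ nearest to a point of $K_J+\mathcal C_J$ lies in $K_J$. Hence these sets are disjoint from each other and from $K$.

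Let $o_J$ be the common projection of the points of $K_J$ onto the span of $(\mathsf n_j)_{j\in J}$. Let $c_J=\mathbb P(Z\le y\mid Z_J=y_J)$. For a subset $E$ of that span, the event $z\in K_J+E$ is the intersection of two independent events. One is that the projection of $z$ lies in $o_J+E$, and the other has probability $c_J$.

For $J=\{j\}$ this gives $\mathbb E[Z_j;\,z\in K_J+\mathcal C_J]=c_J\phi(y_j)=\partial_j\mathcal P$, where $\phi$ is the normal density. By disjointness, $\sum_j\partial_j\mathcal P\le g$, which is the density bound.

For $J=\{j,k\}$, write $\Sigma_{jk}=\cos\vartheta$ and let $\phi_2$ be the standard planar Gaussian density. Then $\partial_j\partial_k\mathcal P=c_J\phi_2(o_J)/\sin\vartheta$, so
$$(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}\;\partial_j\partial_k\mathcal P\le\vartheta\,c_J\phi_2(o_J).$$
If $|o_J|>R$, the right side is at most $e^{-R^2/2}$. Otherwise, let $E$ be the part of $\mathcal C_J$ within distance $1/R$ of the origin. It has area $\vartheta/(2R^2)$, and $\phi_2\ge e^{-3/2}\phi_2(o_J)$ on $o_J+E$. So the right side is at most $CR^2\,\mathbb P(z\in K_J+E)$.

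The sets $K_J+E$ are disjoint and lie in $\{Z\le y+\mathbf 1/R\}\setminus K$. The sum over pairs is therefore at most
$$CR^2[\mathcal P(y+\mathbf 1/R)-\mathcal P(y)]+p^2e^{-R^2/2}.$$

Finally, $s\mapsto1/(1+s^{1/L})$ is completely monotone, so $h$ is a probability mixture of the functions $\prod_j\exp(-\omega e^{\beta x_j})$, $\omega>0$. Hence $h(x)=\mathbb P(x\le Y)$ for some random vector $Y$, and $U(x)=\mathbb E\mathcal P((Y-x)/\sqrt t)$. Averaging the two bounds over $Y$ finishes the proof. ∎

In both cases we now have
$$\|\mathbb Ef(X)\|\le e\Lambda. \tag{10}$$
In Case W this follows from (2). In Case K, $\mathbb Ef(X)\le e\,\mathbb Eb(M(\tilde X))$. Conditioning on $Z$ shows that the distribution function of $M(\tilde X)$ is within $\rho$ of that of $M(Z+y)-r$. Since $b$ is a probability density of total variation $\kappa/2$, Lemma 6 gives $\mathbb Eb(M(\tilde X))\le g+\kappa\rho$.

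## 4. Proof of Proposition A

Throughout this section $t\in[\tau,1]$.

### Step 1. The change of variables

Put $\ell_j=\sigma_j+1/\kappa$, $\eta=(\tau/p^2)^4$ and $\eta_j=\eta/\ell_j$. Define
$$\theta_j(w)=\lambda^{-1}\log\big(1+u_j(w)/\eta_j\big).$$
By (3), $u_j\le C/(\ell_j\sqrt t)$, and this holds for all $t\in(0,1]$. Hence
$$0\le\theta_j\le\Theta:=C_0L/\lambda$$
for an absolute constant $C_0$. For small $\nu$ we have $\kappa\Theta=C_0\nu\le1$.

Fix a sign $\varepsilon\in\{\pm1\}$. By (1), $\theta$ is $3\nu$-Lipschitz in the sup norm. So the equation
$$w=x+\varepsilon\,\theta(w)$$
has a unique solution $w=w(x)$, which is smooth in $(t,x)$ and 2-Lipschitz in $x$. Define
$$V(x)=U(w)+\varepsilon\sum_j\int_0^{\theta_j(w)}\eta_j(e^{\lambda s}-1)\,ds .$$
At its upper limit the integrand equals $u_j(w)$. The terms containing derivatives of $\theta$ therefore cancel, and
$$\nabla V(x)=(\nabla U)(w),\qquad \partial_tV(x)=(\partial_tU)(w)=\tfrac12\operatorname{tr}(\Sigma\nabla^2U)(w). \tag{11}$$
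Each integral lies between $0$ and $\Theta u_j(w)$. Thus (2) gives
$$|V(x)-U(x)|\le C\Theta f(x). \tag{12}$$

### Step 2. The gain

In Steps 2 and 3, the functions $U,u_j,f$, their derivatives, and the quadratic forms are evaluated at $w(x)$. Let
$$\tilde I(v,v')=\sum_j\frac{\partial_vu_j\,\partial_{v'}u_j}{u_j+\eta_j},\qquad \tilde I(v)=\tilde I(v,v)\le I(v)\le N(v).$$
Fix $v$, and let dots denote derivatives as $x$ moves in direction $v$. Then
$$\dot w=v+\varepsilon\dot\theta,\qquad \dot\theta_j=\frac{\partial_{\dot w}u_j}{\lambda(u_j+\eta_j)}.$$
Lemma 5(b) gives $N(\dot\theta)\le C\nu^2\tilde I(\dot w)\le2C\nu^2[\tilde I(v)+N(\dot\theta)]$. For small $\nu$ it follows that
$$N(\dot\theta)\le C\nu^2\tilde I(v). \tag{13}$$
By (11), $\partial_v^2V(x)=\partial_v\partial_{\dot w}U=\partial_v^2U-\varepsilon\sum_j\dot\theta_j\partial_vu_j$. Using (13) and Cauchy–Schwarz,
$$\varepsilon\big[\partial_v^2U-\partial_v^2V(x)\big]=\frac{\tilde I(\dot w,v)}\lambda\ge\frac{\tilde I(v)}{2\lambda}. \tag{14}$$

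### Step 3. A total derivative

Define a vector field by
$$G(x)=(\nabla f)(w(x))\ \text{ in Case K},\qquad G(x)=\nabla(f\circ w)(x)\ \text{ in Case W}.$$
We claim that $|v\cdot\partial_vG-\partial_v^2f|\le C\nu N(v)$.

In Case K, $v\cdot\partial_vG=\partial_v\partial_{\dot w}f$, and the claim follows from Lemma 5(a) and (13).

In Case W, $v\cdot\partial_vG=\partial_{\dot w}^2f+\varepsilon\nabla f\cdot\ddot\theta$. The first term is handled in the same way. For the second, differentiate once more:
$$\lambda\ddot\theta_j=\frac{\partial_{\dot w}^2u_j+\varepsilon\partial_{\ddot\theta}u_j}{u_j+\eta_j}-\frac{(\partial_{\dot w}u_j)^2}{(u_j+\eta_j)^2}.$$
By Lemma 5(a) and (1),
$$\lambda\sum_ju_j|\ddot\theta_j|\le2N(\dot w)+3\beta\sum_ju_j|\ddot\theta_j|.$$
With (2) and (13), this yields $|\nabla f\cdot\ddot\theta|\le C(\kappa/\lambda)N(v)$, proving the claim.

Combining the claim with (5), for small $\nu$,
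$$N(v)\le4I(v)-2\,v\cdot\partial_vG. \tag{15}$$

### Step 4. The differential inequality

Let $(\xi_i')$ be an independent copy of $(\xi_i)$, and put $X_{i,s}=X-a\xi_i+sa\xi_i'$. For a function $q(x;v)$, write
$$\langle q\rangle=\sum_i\int_0^1\mathbb E\,q(X_{i,s};\xi_i')\,ds .$$
Inside these brackets, $N,I,\tilde I$ are evaluated at $w(X_{i,s})$.

For a smooth vector field $Y$, independence and centering give $\mathbb E\,\xi_i\cdot Y(X)=\mathbb E\,\xi_i'\cdot[Y(X_{i,1})-Y(X_{i,0})]$. Hence
$$\mathbb E\,S\cdot Y(X)=a\,\langle v\cdot\partial_vY\rangle. \tag{16}$$

Let $\Psi(t)=\mathbb EV(X)$. For $t<1$, (11) and (16) give
$$2\Psi'(t)=\sum_i\mathbb E(\partial_{\xi_i'}^2U)(w(X))-\langle\partial_v^2V\rangle .$$
We have $\|w(X)-w(X_{i,s})\|_\infty\le4a\delta\le1/\beta$ and $\partial_j\partial_v^2U=-\partial_v^2u_j$. By Lemma 5(a) and (c), replacing $w(X)$ by $w(X_{i,s})$ in the first sum changes it by at most $C_1a\delta\langle N\rangle$, with $C_1$ absolute. Now (14) gives
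$$2\varepsilon\Psi'\ge\frac{\langle\tilde I\rangle}{2\lambda}-C_1a\delta\langle N\rangle. \tag{17}$$
Insert (15) and (16). If $16C_1\nu\le1$, we obtain
$$2\varepsilon\Psi'\ge\frac{\langle\tilde I\rangle}{4\lambda}-4C_1\delta\langle I-\tilde I\rangle+2C_1\delta\,\mathbb E\,S\cdot G(X). \tag{18}$$
At the endpoints, (10) and (12) give
$$\|\Psi(t)-D(t)\|\le C\Theta\Lambda,\qquad t\in\{\tau,1\}. \tag{19}$$

### Step 5. The term $I-\tilde I$

Write $u_j$ as a Gaussian average of its version at time $t/2$, which is bounded by $C/(\ell_j\sqrt t)$. By (4) and Hölder's inequality with exponents $4$ and $4/3$,
$$|\partial_vu_j|\le Ct^{-1/2}|v|_*(\ell_j\sqrt t)^{-1/4}u_j^{3/4}.$$
Since $u_j+\eta_j\ge u_j^{1/4}\eta_j^{3/4}$,
$$I(v)-\tilde I(v)=\sum_j\frac{\eta_j(\partial_vu_j)^2}{u_j(u_j+\eta_j)}\le Ct^{-5/4}\eta^{1/4}|v|_*^2\sum_j\ell_j^{-3/4}u_j^{1/4}.$$

In Case K, $\ell_j\ge1$, so each term of the last sum is at most $Ct^{-1/8}$.

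In Case W, (3) gives $u_j(w(x))\le e\chi_t(x_j)$, where $\chi_t(s)=\mathbb E\chi(s+\sqrt tZ_j)$. Since $\int\chi_t(s)(1+|s|/\ell_j)^4ds\le C$, Hölder's inequality gives $\int\chi_t^{1/4}\le C\ell_j^{3/4}$. So each term of the sum has $r$-integral at most $C$.

In both cases, using $\sum_i\mathbb E|\xi_i'|_*^2=p$,
$$\int_\tau^1\|\langle I-\tilde I\rangle\|\,dt\le Cp^2\eta^{1/4}/\tau=C. \tag{20}$$

### Step 6. Conclusion in Case W

By (11), $f\circ w=-\partial_{\mathbf 1}V$, so $G=\partial_{\mathbf 1}(u\circ w)$ with $u=(u_j)$. By (3), $u(w(x-r\mathbf 1))\to0$ as $|r|\to\infty$. Therefore
$$\int G(x-r\mathbf 1)\,dr=0,$$
and the integral converges absolutely by (2).

Integrate (18) over $t$ and $r$, and add the inequalities for the two signs $\varepsilon$. The terms containing $G$ vanish. After (19) is used to replace $\Psi$ by $D$, the terms containing $D$ cancel. With (20), we get for each sign
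$$\int_\tau^1\|\langle I\rangle\|\,dt\le C\lambda(\Theta+\delta)+C\le CL .$$
Since $N\ge0$, integrating (15) over $r$ and using (16) gives $\int_\tau^1\|\langle N\rangle\|\,dt\le CL$.

By (17), for every $r$,
$$\varepsilon[\Psi(\tau)-\Psi(1)]\le C\delta\int_\tau^1\langle N\rangle\,dt .$$
The right side is nonnegative and has norm at most $C\delta L$. By (19), the positive part of $\varepsilon[D(\tau)-D(1)]$ has norm at most $C(\Theta+\delta L)\le C\delta L/\nu$. Taking both signs proves Proposition A in Case W.

### Step 7. Conclusion in Case K

By (18)–(20) for both signs, it suffices to prove
$$\mathbb E|S\cdot G(X)|\le CL\Lambda\,t^{-3/4}. \tag{21}$$

Write $U_{jk}=\partial_j\partial_kU$. Symmetry of the Hessian gives
$$\partial_jf=\partial_{\mathbf 1}u_j=\partial_{\Sigma e_j}u_j-\sum_{k\ne j}(1-\Sigma_{jk})U_{jk}. \tag{22}$$
Consequently,
$$S\cdot\nabla f=\sum_jS_j\,\partial_{\Sigma e_j}u_j-\sum_{j<k}(1-\Sigma_{jk})(S_j+S_k)U_{jk}. \tag{23}$$

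Take $R^2=2\log(ep^2/t)$, so that $R\le C\sqrt L\,t^{-1/8}$. Apply (4), split according to whether $|Z_j|\le R$, and use (3) on the complement. This gives
$$\sum_j|\partial_{\Sigma e_j}u_j|\le\frac R{\sqrt t}f+\frac{CpRe^{-R^2/2}}t\le\frac{CR}{\sqrt t}(f+1).$$
Summing (22) over $j$ and using (2), we also get
$$\sum_{j<k}(1-\Sigma_{jk})U_{jk}\le\frac{CR}{\sqrt t}(f+1)+\kappa f .$$

Let $\Gamma$ be the least number such that
$$|S_j+S_k|\le\Gamma\Big(\sqrt{(1+\Sigma_{jk})L}+\delta L\Big)\quad\text{for all }j,k,\text{ including }j=k.$$
Bernstein's inequality gives $\mathbb P(\Gamma>s)\le2p^2e^{-csL}$ for $s\ge1$, so $\mathbb E\Gamma^4\le C$.

Insert these bounds and (9) into (23), using $\delta L\le1$ and $\delta L\kappa\le1$. Then use (2) to pass from $w(X)$ to $X$. The result is
$$|S\cdot G(X)|\le C\,\Gamma\,L\,t^{-5/8}\big(1+f(X)+\bar f(X)\big).$$
Both $f(X)$ and $\bar f(X)$ are at most $\Lambda/\sqrt t$ by Lemma 6, and have mean at most $e\Lambda$ by (10). Their $L^{4/3}(\mathbb P)$ norms are therefore at most $C\Lambda t^{-1/8}$. Hölder's inequality proves (21). ∎

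## 5. Proof of Proposition B

Here $0<t\le\tau$, so $a^2\ge1/2$. The interval is short enough to absorb powers of $p$ in all terms except the leading one.

### Step 1. Concentration bounds

Let $Y$ be a sum of independent centered vectors in $\mathbb R^m$, $m\le2$, with entries bounded by $2\delta$. Suppose its covariance $\Omega$ is invertible. By symmetrization, its characteristic function is at most $e^{-\omega^\top\Omega\omega/3}$ in modulus for $|\omega|\le c/\delta$.

Esseen's inequality [Es] bounds the probability of a cube of side $\delta$ by $C\delta^m$ times the integral of this modulus over $|\omega|\le c/\delta$. Hence, if $\varphi\ge0$ varies by a bounded factor on each such cube,
$$\mathbb E\varphi(Y)\le C(\det\Omega)^{-1/2}\int\varphi. \tag{24}$$

For $k\ne j$, let $d_{jk}^2=\operatorname{Var}(S_k-\Sigma_{jk}S_j/\sigma_j^2)$. For every nonnegative function $Q$ of $Z$,
$$\|\mathbb E\,Q\chi(\tilde X_j)\|\le C\,\mathbb EQ,\qquad \|\mathbb E\,Q\chi(\tilde X_j)\tilde\chi(\tilde X_j-\tilde X_k)\|\le\frac{C\,\mathbb EQ}{d_{jk}}. \tag{25}$$
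To see this, condition on $Z$. In Case K, apply (24) to $aS_j$ and to $a(S_j,S_j-S_k)$; the latter has covariance determinant $a^4d_{jk}^2$. In Case W, integrate over $r$ first. Then apply (24) to $a(S_j-S_k)$, whose variance is at least $a^2d_{jk}^2$.

Next, let $Y$ be a scalar function of the summands and their copies. Then
$$\|\mathbb E\,|Y|(1+|Z|_*)\chi(\tilde X_j)\|\le C\sqrt p\;t^{-1/4}(\mathbb EY^2)^{1/2}. \tag{26}$$
In Case W, integrate over $r$. In Case K, use $\mathbb E[|Z|_*\mid Z_j]\le|Z_j|+\sqrt p$. It shows that the average of $(1+|Z|_*)\chi(\tilde X_j)$ over $Z$ is at most $C\sqrt{p/t}$. By (25), this average has mean at most $C\sqrt p$. Now apply Cauchy–Schwarz.

Finally, put
$$P_j=\mathbb E\psi_j(\tilde X)+\mathbb E\big[(1+|z_j|)^3\,1_{\{|z_j|>3\sqrt L\}}\,\chi(\tilde X_j)\big].$$
By (25), the second term has norm at most $C/p$. By (3),
$$\mathbb E(1+|z_j|)^m\psi_j(\tilde X)\le CL^{m/2}P_j,\qquad m=1,3. \tag{27}$$

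### Step 2. The derivative

We have $2D'(t)=\sum_jT_j$, where
$$T_j=\mathbb E\big[a^{-1}S_ju_j(X)-\partial_{\Sigma e_j}u_j(X)\big].$$
We claim that
$$|T_j|\le C\omega_j(t)P_j+\mathcal E_j,\qquad \|\mathcal E_j\|\le C\delta p^2t^{-3/4}, \tag{28}$$
where
$$\omega_j(t)=\min\big\{\sigma_j(L/t)^{1/2},\ \delta^2\sigma_j^{-1}(L/t)^{3/2}\big\}.$$

*Suppose $\sigma_j^2t\le\delta^2L$.* By (4) and (27), the second term of $T_j$ is at most $C\omega_jP_j$ in absolute value. By (26), the first has norm at most $C\sqrt p\,t^{-1/4}\sigma_j\le C\delta\sqrt{pL}\,t^{-3/4}$.

*Suppose $\sigma_j^2t>\delta^2L$.* Put $v_i=\xi_i'-\xi_i$. Then
$$\mathbb ES_ju_j(X)=\tfrac12\sum_i\mathbb E\,v_{ij}[u_j(X+av_i)-u_j(X)].$$
Write the difference as the integral of a derivative and apply the trapezoid rule. Exchanging $\xi_i$ and $\xi_i'$ shows that the two endpoint terms have the same expectation. Hence
$$T_j=\mathbb E\,\partial_{Y_j}u_j(X)-\frac{a^2}4\sum_i\int_0^1s(1-s)\,\mathbb E\,v_{ij}\,\partial_{v_i}^3u_j(X+sav_i)\,ds,$$
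where $Y_j=\frac12\sum_iv_{ij}v_i-\Sigma e_j$.

The vector $Y_j$ is a centered sum of independent terms, so $\mathbb E|Y_j|_*^2\le2\delta^2p$. By (3), (4) and (26), the first term of $T_j$ has norm at most $C\delta p\,t^{-3/4}$.

For the second term, write $v=v_i$ as $v^\parallel+v^\perp$, where $v^\parallel=v_{ij}\Sigma e_j/\sigma_j^2$. Then
$$v_j^\perp=0,\qquad |v^\parallel|_*=|v_{ij}|/\sigma_j\le|v|_*,\qquad \sum_i\mathbb E(v_{ik}^\perp)^2=2d_{jk}^2,$$
and
$$\partial_v^3=\partial_{v^\parallel}^3+\sum_{k\ne j}v_k^\perp\,\partial_k\big(\partial_v\partial_{v+v^\parallel}+\partial_{v^\parallel}^2\big).$$
Apply (4) to $\partial_{v^\parallel}^3$, $\partial_{v+v^\parallel}$ and $\partial_{v^\parallel}^2$, and apply (3) to the remaining derivatives. Since $|v^\parallel|_*/\sqrt t\le2$ in the present range of $t$, we obtain, with $\tilde x=x+\sqrt tZ$,
$$\begin{aligned}|\partial_v^3u_j(x)|\le{}&C\Big(\frac{|v_{ij}|}{\sigma_j\sqrt t}\Big)^3\mathbb E(1+|z_j|)^3\psi_j(\tilde x)\\&+\frac{C|v|_*}{\sqrt t}\sum_{k\ne j}|v_k^\perp|\;\mathbb E(1+|Z|_*+z_j^2)\chi(\tilde x_j)\tilde\chi(\tilde x_j-\tilde x_k).\end{aligned}$$

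The right side changes by a bounded factor when $x$ moves by at most $2\delta$ in the sup norm. So we may replace $x=X+sav_i$ by $X-a\xi_i+a\xi_i''$, where $\xi_i''$ is a third independent copy. This point has the law of $X$ and is independent of $v_i$.

Multiply by $|v_{ij}|$, take expectations and sum over $i$, using
$$\sum_i\mathbb Ev_{ij}^4\le8\delta^2\sigma_j^2,\qquad \sum_i\mathbb E|v_{ij}||v_{ik}^\perp||v_i|_*\le4\delta\,d_{jk}\sqrt p .$$
By (27), the first line contributes at most $C\omega_jP_j$. By (25), the second contributes a term of norm at most $C\delta p^2t^{-1/2}$. This proves (28).

### Step 3. Integration

The terms $\mathcal E_j$ contribute at most $C\delta p^3\tau^{1/4}\le C\delta$. Also $\int_0^\infty\omega_j\,dt=4\delta L$ for every $j$.

In Case K, all the $\omega_j$ coincide, and $\|\sum_jP_j\|\le C\Lambda$ by (10). This proves the proposition in that case.

In Case W, $\|P_j\|\le p_j(t)+C/p$, where $p_j(t)=\mathbb E\pi_j(\tilde X)$ does not depend on $r$. Since $\partial_v\pi_j=\beta\pi_j\sum_k\pi_k(v_j-v_k)$,
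$$|p_j'(t)|\le C\sum_{k\ne j}\mathbb E\,\tilde\chi(\tilde X_j-\tilde X_k)\Big(\frac{|Z_j-Z_k|}{\sqrt t}+|S_j-S_k|\Big)\le\frac{Cp}{\sqrt t}.$$
For the first term we conditioned on $Z$ and used (24). For the second we conditioned on $S$ and used the Gaussian density bound for $\sqrt t(Z_j-Z_k)$.

Thus $p_j(t)\le p_j(0)+C/p$ on $[0,\tau]$. Since $\sum_jp_j(0)=1$, we conclude that $\sum_j\int_0^\tau\omega_j\|P_j\|\,dt\le C\delta L$. ∎

## 6. Proofs of the main results

Let $\Xi$ be an independent standard logistic variable. As functions of $r$, $D(0)$ and $D(1)$ are the distribution functions of $F(S+y)-\Xi/\kappa$ and $F(Z+y)-\Xi/\kappa$. Propositions A and B give
$$\|D(0)-D(1)\|\le\mathcal D:=C\delta L\Lambda/\nu .$$

**Proof of Theorem 2.** On the line, $W_1$ is the $L^1$ distance between distribution functions. Since $0\le F-M\le1/\kappa$,
$$W_1\big(M(S+y),M(Z+y)\big)\le\mathcal D+C/\kappa\le C\delta L/\nu^2 .$$
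Fix $\nu$ small enough for Section 4. ∎

**Proof of Theorem 1.** Let $J(r)=\mathbb P(M(S+y)\le r)-\mathbb P(M(Z+y)\le r)$, so that $|J|\le\rho$. Lemma 6 and $0\le F-M\le1/\kappa$ give
$$|\mathbb EJ(r+\Xi/\kappa)|\le\mathcal D+g/\kappa\quad\text{for all }r.$$
For $s\ge0$, Lemma 6 also gives $J(s)\ge J(0)-gs$ and $J(-s)\le J(0)+gs$.

Take $r=\pm2/\kappa$, according to the sign of $J(0)$. Since $\mathbb P(\Xi\ge-2)>3/4$,
$$\tfrac34|J(0)|-\tfrac14\rho\le\mathcal D+Cg/\kappa .$$
Take the supremum over $y$. Since $\Lambda=g+\kappa\rho$ and $\delta L\kappa=\nu^2$,
$$\rho\le C\nu\rho+C\delta gL/\nu^2 .$$
The constant $C$ does not depend on $\nu$. Fix $\nu$ small enough for Section 4 and so that $C\nu\le1/2$. ∎

**Proof of Corollary 3.** Take an $L^2(P)$-net of $\mathcal F$ with radius $s=\|\mathsf F\|_{P,2}/\sqrt n$ and logarithmic cardinality at most $Cv\log(An)$. Theorem 2 gives the stated bound for the maxima over the net.

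The differences between members of $\mathcal F$ and their net points form a VC-type class with envelope $2\mathsf F$ and $L^2(P)$-radius $s$. By [CCK14, Corollary 5.1], the expected supremum of $|\mathbb G_n|$ over this class is at most
$$C\Big[s\sqrt{v\log(An)}+\frac{m_nv\log(An)}{\sqrt n}\Big].$$
Dudley's entropy bound gives the first of these terms for $\mathbb G_P$. Since $s\le m_n/\sqrt n$, the result follows. ∎

**Proof of Corollary 4.** Consider the vector with coordinates $\pm\mathbf a_{\alpha j}\cdot\mathbf e/(\sigma\|\mathbf a_{\alpha j}\|_2)$. It has unit variances, its maximum is $T/\sigma$, and its $i$-th summand has sup norm at most $\mu|\mathbf e_i|/\sigma$.

The distribution function of $T^*$ is $g$-Lipschitz, by Lemma 6 and approximation of a singular covariance. For bounded errors, Theorem 1 bounds the Kolmogorov distance between $T/\sigma$ and $T^*$ by $\Delta$. In general this distance is at most $(2gW_1)^{1/2}$, and Theorem 2 applies. Finally, replacing $q$ by $q(1\pm\zeta)$ changes the Gaussian probability by at most $gq\zeta$. ∎
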